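\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Rm}{\mathrm{Rm}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Div}{div}
\numberwithin{equation}{section}

\begin{document}
\title[The Yamabe flow on orbifolds and ALE spaces]
{The Yamabe flow on Einstein orbifolds\\[2pt] and Ricci-flat ALE spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The conformal compactification of a non-flat Ricci-flat ALE space is an
orbifold on which the Yamabe flow cannot converge. We determine the
asymptotic behavior of the flow, in every dimension and for all initial
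data. There is exactly one bubble, and it is a spherical football. The
singularity is of Type~II, its model is the ALE space itself, and the
maximum of the curvature is asymptotic to an explicit multiple of
$|\log(T-t)|^{2/n}/(T-t)$. The main tool is a monotonicity formula for
the Yamabe flow in an Einstein conformal class. The same formula shows
that the flow converges for all initial data in the conformal class of
any closed positive Einstein orbifold.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Hamilton introduced the Yamabe flow
\begin{align}
\label{flow}
\partial_t g(t) = - R_{g(t)}\, g(t)
\end{align}
as a parabolic approach to the Yamabe problem. On closed manifolds,
convergence of the volume-normalized flow was proved in increasing
generality by Chow \cite{Chow}, Ye \cite{Ye}, Schwetlick-Struwe
\cite{SS} and Brendle \cite{Brendle1, Brendle2}. The general result
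depends on the positive mass theorem. In a positive conformal class it
says that a solution of \eqref{flow} shrinks to a point at a finite time
$T$, with curvature of order $(T-t)^{-1}$. Such a singularity is said to
be of Type~I. Faster blow-up, called Type~II, is known to occur on
non-compact manifolds; see for example \cite{CD}.

On an orbifold the flow may have nothing to converge to. Viaclovsky
\cite{Viaclovsky} used Obata's integration by parts \cite{Obata} to
prove that a conformally compactified non-flat hyperk\"ahler ALE space
carries no conformal metric of constant scalar curvature. His argument
also applies to Ricci-flat ALE spaces in other dimensions. Carron, Olsen
Lye and Vertman \cite{OV, COV} developed the Yamabe flow on singular
spaces and proved a concentration-compactness alternative. They deduced
that on these orbifolds the conformal factor tends weakly to zero and
bubbling occurs, and they studied the Eguchi-Hanson case in detail
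\cite[Section 6]{COV}.

\subsection{Singularities on ALE spaces}
Concentration-compactness does not determine the singularity. For
initial data of large energy it allows many bubbles, at unrelated
scales, and it gives no rate. In this paper we solve the problem of
describing the singularity for arbitrary initial data.

Let $(X^n,g)$ be a non-flat Ricci-flat ALE manifold with group $\Gamma$
at infinity, so that $n \geq 4$. Let $\hat{X} = X \cup \{\infty\}$ be its
orbifold conformal compactification; see Section~\ref{ale} for the
definitions. There is a function $\rho \geq 1$ on $X$, asymptotic to the
square of the radius, with $\Delta \rho = 2n$. Define positive constants
\begin{align}
\label{constants}
\beta = \int_X |\nabla^2 \rho - 2g|^2 \, dV_g, \qquad
V = \frac{\Vol(S^n)}{|\Gamma|}, \qquad
\kappa = \frac{(n+1)\beta}{8(n-1)V}.
\end{align}
The \emph{football} $S^n/\Gamma$ is the quotient of the unit sphere by
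the suspension of the action of $\Gamma$ on $S^{n-1}$.

\begin{theorem}
\label{main}
Let $g(t)$, $0 \leq t < T$, be any maximal solution of \eqref{flow} in
the conformal class of $\hat{X}$. Then $T < \infty$. Put
$L(t) = \big( \kappa \, |\log (T-t)| \big)^{1/n}$. As $t \to T$,
\begin{align}
\label{profile}
g(t) = (1 + o(1))\, n(n-1)(T-t)
\Big( L + \frac{\rho}{4L} \Big)^{-2} g
\end{align}
uniformly on $X$. Moreover, the metrics
$\tilde{g} = g(t)/\big(n(n-1)(T-t)\big)$ converge to the football
$S^n/\Gamma$ in the Gromov-Hausdorff sense, the metrics $L^2 \tilde{g}$
converge smoothly to $g$ on compact subsets of $X$, and
\begin{align}
\label{curvrate}
\lim_{t \to T} \frac{(T-t) \sup |\Rm_{g(t)}|}{|\log(T-t)|^{2/n}}
= \frac{\kappa^{2/n}}{n(n-1)} \max_X |\Rm_g|.
\end{align}
\end{theorem}

Thus every solution on these compact orbifolds has a Type~II
singularity, and to leading order it depends on the initial metric only
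through $T$. No symmetry, energy bound, special holonomy or stability is
assumed. For the Eguchi-Hanson space the limit in \eqref{curvrate} is
$\sqrt{5/3}$; see Section~\ref{eh}.

The volume-normalized flow is
$\partial_\tau \bar{g} = -(R - \bar{R}) \bar{g}$, where $\bar{R}$ is the
average scalar curvature. For this flow the result reads as follows.

\begin{corollary}
\label{normalized}
Every solution of the normalized Yamabe flow on $\hat{X}$ with volume
$V$ satisfies
\begin{align*}
\bar{g}(\tau) = (1+o(1)) \Big( L + \frac{\rho}{4L} \Big)^{-2} g,
\qquad L = \big( n(n-1) \kappa \tau \big)^{1/n},
\end{align*}
uniformly on $X$ as $\tau \to \infty$. In particular, all of the volume
concentrates at the orbifold point, in a single bubble.
\end{corollary}

\begin{remark}
Up to a constant change of time scale, \eqref{flow} on $X$ is the fast
diffusion equation $\partial_t U = \Delta U^{(n-2)/(n+2)}$. On $\RR^n$,
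the extinction profile of its fast decaying solutions was found by del
Pino and S\'aez \cite{DS}, and $\sup U$ is of order $(T-t)^{(n+2)/4}$.
By Theorem~\ref{main}, on $X$ this order is multiplied by
$|\log(T-t)|^{-(n+2)/(2n)}$. Logarithmic corrections of a different
origin occur for the Dirichlet problem; see Galaktionov-King \cite{GK}.
\end{remark}

\subsection{Einstein orbifolds}
The proof rests on a parabolic version of Obata's identity,
Theorem~\ref{mono}. In an Einstein conformal class it provides a
monotone quantity which, unlike the Yamabe energy, controls a
supercritical norm of the conformal factor. When the Einstein metric is
compact, this rules out bubbling altogether.

\begin{theorem}
\label{einstein}
Let $(M^n,g)$, $n \geq 3$, be a closed connected Einstein orbifold of
positive scalar curvature. For every initial metric in $[g]$, the
normalized Yamabe flow converges smoothly to an Einstein metric.
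\end{theorem}

The singular set need not be discrete. For manifolds the statement
follows from the work cited above, but our proof uses neither the
positive mass theorem nor moving planes.

On an ALE space, the monotone quantity is comparable to the reciprocal
of the smallest length scale of the solution. A second quantity,
weighted by $\rho$, measures the largest scale. It is not monotone, and
the defect involves $\nabla^2 \rho - 2g$. The two quantities are studied
in Section~\ref{scales}. In Section~\ref{single} we prove that their
product stays bounded, which excludes multiple bubbles. In
Section~\ref{asymptotics} they give matching upper and lower bounds for
the rate.

\section{Ricci-flat ALE spaces}
\label{ale}

We write $\Delta = \Div \nabla$, and $A^\circ$ for the trace-free part
of a symmetric tensor $A$. Regularity on an orbifold is measured in
local uniformizing charts.

\begin{definition}
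A complete connected Ricci-flat manifold $(X^n,g)$ is \emph{ALE} if the
complement of a compact set is identified with
$(\RR^n \setminus B)/\Gamma$, where $B$ is a ball about the origin and
$\Gamma \subset \mathrm{O}(n)$ is a finite group acting freely on
$S^{n-1}$, in such a way that
\begin{align}
\label{decay}
\partial^k (g_{ij} - \delta_{ij}) = O(|x|^{-n-k})
\quad \text{for all } k \geq 0.
\end{align}
\end{definition}

Any positive order of decay can be improved to \eqref{decay} by a change
of coordinates \cite{BKN, CT, KS}. We assume throughout that $X$ is not
flat. Then $\Gamma \neq \{1\}$, by the Bishop-Gromov theorem.

Fix $o \in X$ and a smooth function $r \geq 1$ which equals $|x|$
outside a compact set. In the coordinates $y = x/|x|^2$, the metric
$\hat{g} = r^{-4} g$ is $\delta_{ij} + O(|y|^n)$, with the corresponding
bounds on derivatives. It therefore extends to a $C^{3,\alpha}$ orbifold
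metric on $\hat{X}$. By a metric in the conformal class of $\hat{X}$ we
mean a multiple of $\hat{g}$ by a positive $C^{2,\alpha}$ function on
$\hat{X}$. This class has positive Yamabe constant, because $X$ is
scalar-flat and satisfies the Euclidean-type Sobolev inequality.

The notation $A \asymp B$ means that $A/B$ lies between two positive
constants. Every ball of radius $\sigma$ in $X$ has volume
$\asymp \sigma^n$. Normalize the Green's function so that
$G(p,\cdot) \sim d(p,\cdot)^{2-n}$ near $p$. The estimates of Li-Yau
\cite{LY} and Cheng-Yau \cite{CY} give
\begin{align}
\label{green}
G \asymp d^{2-n}, \qquad |\nabla G| \leq C d^{1-n}.
\end{align}
We also use the standard Harnack inequality for non-negative Ricci
curvature: if $u > 0$ and $|\Delta u| \leq A \sigma^{-2} u$ on
$B(p,2\sigma)$, then $\sup u \leq C(A) \inf u$ on $B(p,\sigma)$.

\subsection{A function of quadratic growth}
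A theorem of Tashiro \cite{Tashiro} says that a complete manifold
carrying a function $w$ with $\nabla^2 w = cg$, for a constant
$c \neq 0$, is Euclidean space. The next lemma gives a substitute for
such a function on $X$. In dimension four it was used by Biquard and
Hein \cite{BH}, and $\beta$ is then a negative multiple of their
renormalized volume.

\begin{lemma}
\label{rholemma}
There is a smooth function $\rho \geq 1$ with $\Delta \rho = 2n$ and
$\rho = r^2 + \mathrm{const} + O(r^{5/2-n})$, with the corresponding
bounds on derivatives. The tensor $h = \nabla^2 \rho - 2g$ satisfies
\begin{align}
\label{hprop}
\operatorname{tr} h = 0, \qquad \Div h = 0, \qquad |h| \leq C r^{-n},
\qquad 0 < \beta = \int_X |h|^2 < \infty.
\end{align}
\end{lemma}

\begin{proof}
We have $\Delta r^2 - 2n = O(r^{-n})$. For $0 < \delta < n-2$, the
Laplacian is an isomorphism between the weighted H\"older spaces of
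functions decaying like $r^{-\delta}$ and like $r^{-\delta-2}$; see
\cite[Section 8.3]{Joyce}. Taking $\delta = n - 5/2$ and adding a
constant, we obtain $\rho$, and $h = O(r^{1/2-n})$ with derivatives.

Since $g$ is Ricci-flat, $\Div h = d \Delta \rho = 0$, and $h$ lies in
the kernel of the Lichnerowicz Laplacian. So the Euclidean Laplacian of
each component $h_{ij}$ is $O(r^{-2n-3/2})$. Hence, near infinity,
$h_{ij}$ is the sum of a term $O(r^{1/2-2n})$ and a Euclidean harmonic
function which is $O(r^{1/2-n})$. The latter has an expansion in
homogeneous terms of integer degree, so it is $O(r^{-n})$. Finally,
$h \not\equiv 0$ by Tashiro's theorem.
\end{proof}

\subsection{The trace-free Hessian}
We will need a quantitative form of Tashiro's theorem on $X$.

\begin{lemma}
\label{korn}
There are a compact connected domain $\Omega \subset X$ containing $o$
and a constant $C$ such that every $w \in H^2(\Omega)$ satisfies
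\begin{align*}
\Big| \int_\Omega \Delta w \Big|
\leq C \, \Vert (\nabla^2 w)^\circ \Vert_{L^2(\Omega)}.
\end{align*}
\end{lemma}

\begin{proof}
On a Ricci-flat manifold,
\begin{align}
\label{divhess}
\Div (\nabla^2 w)^\circ = \tfrac{n-1}{n} \, d \Delta w.
\end{align}
A solution of $(\nabla^2 w)^\circ = 0$ on a connected domain therefore
has constant Laplacian, and is determined by $w$, $dw$ and $\Delta w$ at
one point. Exhaust $X$ by compact connected domains with smooth
boundary. The spaces of solutions on these domains are
finite-dimensional and the restriction maps are injective, so their
dimensions stabilize. Thus there is a domain $\Omega$ on which every
solution extends to $X$. By Tashiro's theorem, all of these solutions
have $\Delta w = 0$.

On a compact domain with smooth boundary, in dimension at least three,
the trace-free Korn inequality
\begin{align*}
\Vert Y \Vert_{H^1} \leq C \big( \Vert (\mathcal{L}_Y g)^\circ
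\Vert_{L^2} + \Vert Y \Vert_{L^2} \big)
\end{align*}
holds for all vector fields $Y$. (See \cite{Dain}; the Riemannian case
follows by a partition of unity.) Apply it to $Y = \nabla w$. By
Rellich's theorem, the $H^2$-distance from $w$ to the space of solutions
is at most $C \Vert (\nabla^2 w)^\circ \Vert_{L^2}$. The lemma follows.
\end{proof}

\section{A monotonicity formula}
\label{formula}

In this section $M$ denotes either $\hat{X}$ or a smooth closed
connected orbifold of dimension $n \geq 3$, with a conformal class of
positive Yamabe constant. On $\hat{X}$, parabolic Schauder theory shows
that for $t>0$ a solution of \eqref{flow} is smooth on $X$, and that its
conformal factor relative to $\hat{g}$ is $C^{3,\alpha}$ on $\hat{X}$,
together with its time derivatives. In particular the scalar curvature
is $C^2$ and the Ricci tensor is bounded at each such time.

\subsection{The rescaled flow}
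We use one known result about the flow.

\begin{theorem}[\cite{Ye, SS, Brendle1, OV, COV}]
\label{known}
The normalized Yamabe flow on $M$ exists for all $\tau \geq 0$. The
average $\bar{R}$ decreases to a limit $R_\infty > 0$, and
$\sup_M |R - R_\infty| \to 0$ as $\tau \to \infty$.
\end{theorem}

The papers \cite{OV, COV} work on a large class of singular spaces. On
an orbifold one can also follow the proofs for manifolds, which at this
stage use only the maximum principle, local estimates, integration by
parts and the positivity of the Yamabe constant. They give long-time
existence and $\Vert R - \bar{R} \Vert_{L^p} \to 0$ for some
$p > \max\{n/2, 2\}$; see \cite[Sections 2 and 3]{Brendle1}. The
evolving metrics then satisfy a uniform Sobolev inequality, and uniform
convergence follows by Moser iteration from the equation
$\partial_\tau R = (n-1) \Delta R + R(R - \bar{R})$.

The solution of \eqref{flow} is recovered by setting
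\begin{align*}
g(t) = \lambda \bar{g}(\tau), \qquad
\lambda = \exp \Big( - \int_0^\tau \bar{R} \Big), \qquad
dt = \lambda \, d\tau.
\end{align*}
Hence $T = \int_0^\infty \lambda \, d\tau < \infty$, and
\begin{align}
\label{times}
(T-t)/\lambda \to 1/R_\infty, \qquad |\log(T-t)| \sim R_\infty \tau.
\end{align}
Define
\begin{align*}
s = - \tfrac12 \log (T-t), \qquad
\tilde{g}(s) = \frac{g(t)}{n(n-1)(T-t)}, \qquad
f = \frac{R_{\tilde{g}}}{n(n-1)} - 1.
\end{align*}
Then
\begin{align}
\label{rescaled}
\partial_s \tilde{g} = -2 f \tilde{g}.
\end{align}
By Theorem~\ref{known} and \eqref{times}, as $s \to \infty$,
\begin{align}
\label{fzero}
\sup_M |f| \to 0, \quad \text{and} \quad
\Vol(\tilde{g}) \text{ has a finite positive limit.}
\end{align}

\subsection{The formula}
Let $g$ be a fixed Einstein metric in the conformal class. If
$M = \hat{X}$, this is the Ricci-flat metric on $X$. From now on,
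derivatives, norms and integrals refer to $g$ unless marked otherwise.
Write
\begin{align*}
\tilde{g} = \phi^2 g, \qquad v = \phi^{-1}, \qquad
Z = (\nabla^2 v)^\circ, \qquad S = \phi Z.
\end{align*}
For any metric $k$ and any positive function $w$, the trace-free Ricci
tensor $E$ transforms by
\begin{align}
\label{conf}
E_{w^{-2} k} = E_k + (n-2)\, w^{-1} (\nabla_k^2 w)^\circ .
\end{align}
In particular $E_{\tilde{g}} = (n-2) S$. For a positive function $w$
independent of time, put
\begin{align}
\label{Fdef}
\F_w = \int \Big( 1 + \frac{n+1}{2} f \Big) \, w \, \phi^{n+1}.
\end{align}
On a closed Einstein orbifold, $w$ may be any smooth positive function.
On $X$ we take $w = 1$ or $w = \rho$.

\begin{theorem}
\label{mono}
With $\gamma = \frac{2(n+1)}{n(n-1)}$, we have
\begin{align*}
\frac{d}{ds} \F_w = - \frac{n^2-1}{2} \int w f^2 \phi^{n+1}
- \gamma \int \phi^{n-3}
\Big( w |S|^2 - \big\langle S, (\nabla^2 w)^\circ \big\rangle \Big).
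\end{align*}
In particular, $\F_w$ is non-increasing if $(\nabla^2 w)^\circ = 0$.
\end{theorem}

\begin{proof}
Let $\psi = w \phi$, so that
$w \phi^{n+1} dV_g = \psi \, dV_{\tilde{g}}$. Equation \eqref{rescaled}
gives
\begin{align*}
\partial_s f = \tfrac{2}{n} \tilde{\Delta} f + 2f(1+f), \qquad
\partial_s (\psi \, dV_{\tilde{g}}) = -(n+1) f \psi \, dV_{\tilde{g}}.
\end{align*}
When we differentiate \eqref{Fdef}, the two terms $\pm (n+1) f$ cancel,
leaving
\begin{align}
\label{step1}
\frac{d}{ds} \F_w = \int \Big( \frac{n+1}{n} \tilde{\Delta} f
- \frac{n^2-1}{2} f^2 \Big) \psi \, dV_{\tilde{g}}.
\end{align}
We treat the first term by Obata's argument \cite{Obata}, in the form
used on $\hat{X}$ in \cite{Viaclovsky}. The Bianchi identity reads
$\Div_{\tilde{g}} S = \frac{n-1}{2} df$. Integrating by parts twice,
\begin{align}
\label{step2}
\int \psi \, \tilde{\Delta} f \, dV_{\tilde{g}}
= \frac{2}{n-1} \int \big\langle S, (\tilde{\nabla}^2 \psi)^\circ
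\big\rangle_{\tilde{g}} \, dV_{\tilde{g}}.
\end{align}
On $\hat{X}$, the boundary terms on small spheres about $\infty$ tend to
zero, since $\psi$, $d\psi$, $df$ and $S$ are bounded with respect to
$\tilde{g}$.

Now $w^{-2} g = \psi^{-2} \tilde{g}$. Applying \eqref{conf} to both
sides, we find
\begin{align*}
(\tilde{\nabla}^2 \psi)^\circ = \phi \, (\nabla^2 w)^\circ - w \phi S.
\end{align*}
Substitute this in \eqref{step2} and then in \eqref{step1}. The formula
follows, since
$\langle \cdot, \cdot \rangle_{\tilde{g}} \, dV_{\tilde{g}}
= \phi^{n-4} \langle \cdot, \cdot \rangle \, dV_g$ on $2$-tensors.
\end{proof}

\subsection{Proof of Theorem \ref{einstein}}
Scale $g$ so that $R_g = n(n-1)$. By \eqref{fzero} and the monotonicity
of $\F_1$, the integral $\int \phi^{n+1}$ is bounded. The function
$u = \phi^{(n-2)/2}$ satisfies
\begin{align*}
- \Delta u = \tfrac{n(n-2)}{4} \big( (1+f) \phi^2 - 1 \big) u,
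\end{align*}
and the potential is bounded in $L^{(n+1)/2}$. As $(n+1)/2 > n/2$, the
Harnack inequality gives $\sup u \leq C \inf u$. By \eqref{fzero}, it
follows that $C^{-1} \leq \phi \leq C$. The flow is then uniformly
parabolic, so all derivatives of $\phi$ are bounded.

The function $\int \phi^{n-3} |S|^2$ is integrable in $s$. Hence, along
some sequence $s_i \to \infty$, the metrics $\tilde{g}(s_i)$ converge
smoothly to an Einstein metric $g_\infty = w^{-2} g$, where
$(\nabla^2 w)^\circ = 0$. For this $w$ the functional $\F_w$ is
monotone, and its limit can be computed along the sequence $s_i$. With
$\psi = w \phi$, we conclude that both
$\int \psi^{n+1} dV_{g_\infty}$ and
$\int \psi^{n} dV_{g_\infty} = \Vol(\tilde{g})$ tend to
$\Vol(g_\infty)$ as $s \to \infty$. Therefore
\begin{align*}
\int \big( n \psi^{n+1} - (n+1) \psi^n + 1 \big) \, dV_{g_\infty} \to 0.
\end{align*}
The integrand is non-negative, and vanishes only where $\psi = 1$.
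Together with the derivative bounds, this shows that $\psi \to 1$
smoothly. So $\tilde{g}(s) \to g_\infty$, and the normalized flow
converges by \eqref{times}. \qed

\section{Inner and outer scales}
\label{scales}

For the rest of the paper we fix a solution on $\hat{X}$, and take $s$
so large that $|f| \leq 1/(n+1)$. The positive constants $c$ and $C$ may
depend on $X$ and on the solution, but not on $s$. We have
\begin{align}
\label{comparable}
\int \phi^n \asymp 1, \qquad \F_1 \asymp \int \phi^{n+1}, \qquad
\F_\rho \asymp \int r^2 \phi^{n+1}.
\end{align}
Define
\begin{align*}
D = \int \phi^{n-3} |S|^2, \qquad
Q = \int \phi^{n-3} \langle S, h \rangle, \qquad
H = \int \phi^{n-3} |h|^2.
\end{align*}
Theorem~\ref{mono} and the Cauchy-Schwarz inequality give
\begin{align}
\label{ineqs}
\F_1' \leq - \gamma D, \qquad \F_\rho' \leq \gamma Q, \qquad
Q^2 \leq D H.
\end{align}

In terms of $u = \phi^{(n-2)/2}$ and $v = \phi^{-1}$, the scalar
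curvature equation is
\begin{align}
\label{ueq}
- \Delta u &= \tfrac{n(n-2)}{4} (1+f) \phi^2 u, \\
\label{veq}
\Delta v &= \frac{n}{2v} \big( |\nabla v|^2 + 1 + f \big) \geq \phi.
\end{align}
At each time $u = O(r^{2-n})$, so for a dimensional constant $c_n > 0$,
\begin{align}
\label{rep}
u(x) = c_n \int_X G(x,\cdot) \, (1+f) \, \phi^{(n+2)/2}.
\end{align}

\subsection{Points of concentration}
Define the \emph{inner scale} $\ell$ and the \emph{outer scale} $m$ by
\begin{align*}
\ell = \min_X v, \qquad m = \sup_X r^2 \phi.
\end{align*}

\begin{lemma}
\label{points}
We have $\F_1 \asymp 1/\ell$, $\F_\rho \asymp m$, and
$c \leq \ell \leq Cm$. At each time there are points $p, q \in X$ such
that
\begin{align}
\label{pbound}
r(p)^2 &\leq \ell m, &
v &\leq C \Big( \ell + \frac{d(p,\cdot)^2}{\ell} \Big), \\
\label{qbound}
c \ell m \leq r(q)^2 &\leq C m^2, &
v &\leq C \Big( \frac{r(q)^2}{m} + \frac{m \, d(q,\cdot)^2}{r(q)^2} \Big).
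\end{align}
\end{lemma}

\begin{proof}
Suppose that $\phi \leq C/\sigma$ on a ball $B(z,2\sigma)$, and that
$\phi(z) \geq c/\sigma$. By \eqref{ueq} and the Harnack inequality, and
then by \eqref{rep} and \eqref{green},
\begin{align}
\label{bump}
\phi \geq \frac{c}{\sigma} \ \text{ on } B(z,\sigma), \qquad
v \leq C \Big( \sigma + \frac{d(z,\cdot)^2}{\sigma} \Big)
\ \text{ on } X.
\end{align}
Apply this with $\sigma = \ell$, at a maximum point $p$ of $\phi$. We
get \eqref{pbound} and $\F_1 \geq c/\ell$. The bounds
$\F_1 \leq C/\ell$ and $\F_\rho \leq Cm$ follow from
\eqref{comparable}. Since $\F_1$ is non-increasing, $\ell \geq c$. Since
$\int \phi^n \geq c$, we also have $m \geq c$.

To find $q$, let $A$ be a large constant, and let $m_0$ be the maximum
of $r^2 \phi$ on $\{ r \leq Am \}$. Write $u = u_1 + u_2$ by splitting
the integral in \eqref{rep} into $\{ r \leq Am \}$ and $\{ r > Am \}$.
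Using $\phi \leq m r^{-2}$, we find that for $r(x) \geq Am$,
\begin{align*}
u_2(x) \leq C m^{\frac{n+2}{2}} \int_{r > Am} d(x,\cdot)^{2-n} r^{-n-2}
\leq C A^{-2} m^{\frac{n-2}{2}} r(x)^{2-n}.
\end{align*}
On the same region, $u_1$ is harmonic and tends to zero at infinity, and
$u_1 \leq u$ on its boundary. Comparison with $G(o,\cdot)$ gives
$u_1 \leq C m_0^{(n-2)/2} r^{2-n}$ there. The constants are independent
of $A$, and so
\begin{align*}
m^{\frac{n-2}{2}} \leq C m_0^{\frac{n-2}{2}}
+ C A^{-2} m^{\frac{n-2}{2}}.
\end{align*}
Fixing $A$ large, we obtain $m_0 \geq cm$. Let $q$ be a point where
$m_0$ is attained. Then $r(q) \leq Am$ and
$r(q)^2 = m_0 v(q) \geq c \ell m$.

Put $\sigma = \delta \, r(q)^2/m \leq \delta A \, r(q)$, where
$\delta > 0$ is a fixed number, so small that $r \geq r(q)/2$ on
$B(q,2\sigma)$. Then \eqref{bump} applies at $q$. It gives
\eqref{qbound} and $\F_\rho \geq c \, r(q)^2/\sigma \geq cm$. The bounds
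on $r(q)$ imply $\ell \leq Cm$.
\end{proof}

\subsection{The error term}
The next estimate compares the error in the evolution of $\F_\rho$ with
the dissipation of $\F_1$.

\begin{lemma}
\label{core}
We have $D \geq c \, \phi(o)^{n+1}$ and $H \leq C \phi(o)^{n-3}$.
\end{lemma}

\begin{proof}
Since $\phi \leq 1/\ell \leq C$, the Harnack inequality holds for $u$ on
all unit balls. So $\phi \asymp \phi(o)$ on the domain $\Omega$ of
Lemma~\ref{korn}. That lemma and \eqref{veq} give
$\Vert Z \Vert_{L^2(\Omega)} \geq c \, \phi(o)$. As
$D = \int \phi^{n-1} |Z|^2$, the first bound follows.

For any $x$, we have $u \geq c \, u(x)$ on $B(x,1)$. Since $u$ is
positive and superharmonic, comparison with $G(x,\cdot)$ gives
$u(o) \geq c \, u(x) r(x)^{2-n}$. That is, $\phi \leq C r^2 \phi(o)$.
Next, by \eqref{green},
$\int_{B(o,\sigma)} G(\cdot,z) \leq C \sigma^n G(o,z)$ for every $z$. So
\eqref{rep} implies $\int_{B(o,\sigma)} u \leq C \sigma^n u(o)$. Write
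$\phi^{n-3} = u \, \phi^{(n-4)/2}$ and use \eqref{hprop}. For
$\sigma \geq 1$,
\begin{align*}
\int_{\sigma \leq r \leq 2\sigma} \phi^{n-3} |h|^2
\leq C \sigma^{-2n} \big( \sigma^2 \phi(o) \big)^{\frac{n-4}{2}}
\sigma^n u(o) = C \sigma^{-4} \phi(o)^{n-3}.
\end{align*}
Summing over $\sigma = 1, 2, 4, \dots$ proves the second bound.
\end{proof}

\section{Exclusion of multiple bubbles}
\label{single}

\begin{proposition}
\label{product}
The product $\F_1 \F_\rho$ is bounded as $s \to \infty$. Equivalently,
$m \asymp \ell$.
\end{proposition}

\begin{proof}
Suppose not. Then there is a sequence of times $s_i \to \infty$ at which
$\F_1 \F_\rho \to \infty$ and $(\F_1 \F_\rho)' \geq 0$. We work at these
times and omit the index. Put $\Lambda^2 = \F_\rho/\F_1$. By
Lemma~\ref{points},
\begin{align}
\label{Lambda}
\Lambda^2 \asymp \ell m, \qquad m/\ell \to \infty, \qquad
\Lambda/\ell \to \infty, \qquad \Lambda \to \infty.
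\end{align}
We will show that $v$ is close to a non-constant radial quadratic at the
intermediate scale $\Lambda$. This will contradict \eqref{qbound}.

\medskip\noindent
\emph{Step 1: the trace-free Hessian is small.}
By \eqref{ineqs},
\begin{align*}
0 \leq \F_\rho' + \Lambda^2 \F_1' \leq \gamma (Q - \Lambda^2 D).
\end{align*}
So $\Lambda^4 D \leq H$. Lemma~\ref{core} gives
$H \leq C D^{(n-3)/(n+1)}$, and hence
\begin{align*}
\int \phi^{n-1} |Z|^2 = D \leq C \Lambda^{-n-1}.
\end{align*}
If $\sigma \geq \ell$, then $v \leq C \sigma^2/\ell$ on $B(p,\sigma)$ by
\eqref{pbound}. The integral of $|Z|^2$ over this ball is thus at most
$C (\sigma^2/\ell)^{n-1} \Lambda^{-n-1}$. Using $\ell \geq c$, we obtain
\begin{align}
\label{Zsmall}
\Big( \sigma^{-n} \int_{B(p,\sigma)} |Z|^2 \Big)^{1/2}
\leq \frac{C}{\ell} \, \Lambda^{-3/2}
\Big( \frac{\sigma}{\Lambda} \Big)^{\frac{n-2}{2}}
\qquad \text{for all } \sigma \geq \ell.
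\end{align}

\medskip\noindent
\emph{Step 2: the Laplacian is not small.}
We average $\Delta v$ using the function $b = G(p,\cdot)^{1/(2-n)}$, as
in the work of Colding and Minicozzi \cite{CM}. By \eqref{green},
$b \asymp d(p,\cdot)$ and $|\nabla b| \leq C$. If $\Psi$ is smooth, and
constant near zero, then
\begin{align}
\label{radial}
\Delta \Psi(b) = \Big( \Psi''(b) + \frac{n-1}{b} \Psi'(b) \Big)
|\nabla b|^2.
\end{align}
Fix a smooth function $\theta \geq 0$ supported in $(1,2)$, with
$\int_{\RR^n} \theta(|x|) \, dx = 1$. Set
\begin{align*}
\mu_\sigma = \sigma^{-n} \theta(b/\sigma) |\nabla b|^2, \qquad
P(\sigma) = \int \mu_\sigma \, \Delta v.
\end{align*}
The flux of $\nabla G$ through its level sets is constant, so
$\int \mu_\sigma = 1$ by the coarea formula. By \eqref{veq} and
\eqref{pbound}, $P(\ell) \geq c/\ell$.

The function $\theta(|x|) - 2^{-n} \theta(|x|/2)$ has integral zero on
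$\RR^n$. It is therefore the Laplacian of a radial function $\Psi(|x|)$
which is constant for $|x| \leq 1$ and vanishes for $|x| \geq 4$. By
\eqref{radial}, $\mu_\sigma - \mu_{2\sigma} = \Delta \zeta$, where
$\zeta = \sigma^{2-n} \Psi(b/\sigma)$ is supported in $B(p,C\sigma)$.
Bochner's formula gives
$\int |\nabla^2 \zeta|^2 = \int (\Delta \zeta)^2 \leq C \sigma^{-n}$.
From \eqref{divhess} and \eqref{Zsmall}, for $\sigma \geq \ell$,
\begin{align*}
|P(\sigma) - P(2\sigma)|
= \frac{n}{n-1} \Big| \int \langle Z, \nabla^2 \zeta \rangle \Big|
\leq \frac{C}{\ell} \, \Lambda^{-3/2}
\Big( \frac{\sigma}{\Lambda} \Big)^{\frac{n-2}{2}}.
\end{align*}
Sum this over $\sigma = 2^j \ell \leq \Lambda$. Since
$\Lambda \to \infty$, we find that $P(\sigma) \geq c/\ell$ for some
$\sigma \in [\Lambda, 2\Lambda]$.

Now $\Delta v > 0$, $\mu_\sigma \leq C \Lambda^{-n}$, and
$r(p) \leq C \Lambda$. So there is a fixed smooth, compactly supported
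function $\chi \geq 0$ on $[0,\infty)$, equal to $1$ on a sufficiently
long interval starting at zero, such that
\begin{align}
\label{nondeg}
\int v \, \Delta \big( \chi(r/\Lambda) \big)
= \int \chi(r/\Lambda) \, \Delta v \geq c \, \Lambda^n/\ell.
\end{align}

\medskip\noindent
\emph{Step 3: the limit.}
Lift $v$ to the ALE coordinates, and set
\begin{align*}
\hat{v}(x) = \ell \, \Lambda^{-2} \, v(\Lambda x).
\end{align*}
By \eqref{pbound} and \eqref{Lambda}, $0 < \hat{v} \leq C(1+|x|^2)$.
After passing to a subsequence, $\hat{v}$ converges weakly in
$L^2_{\mathrm{loc}}(\RR^n \setminus \{0\})$ to a $\Gamma$-invariant
function $v_\infty \geq 0$. The metrics $\Lambda^{-2} g$ converge
smoothly to the Euclidean metric away from the origin. The trace-free
Hessian of $\hat{v}$ in these metrics has norm $\ell |Z|$, which tends
to zero in $L^2_{\mathrm{loc}}$ by \eqref{Zsmall}. So $v_\infty$ has
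vanishing trace-free Hessian, and is the sum of an affine function and a
multiple of $|x|^2$. The group $\Gamma$ fixes no non-zero vector, so
\begin{align*}
v_\infty = a_0 + a_2 |x|^2, \qquad a_0 \geq 0.
\end{align*}
Passing to the limit in \eqref{nondeg} gives
$\int_{\RR^n} v_\infty \, \Delta \chi(|x|) \, dx > 0$. Therefore
$a_2 > 0$.

On the other hand, \eqref{qbound} and \eqref{Lambda} give
\begin{align*}
\hat{v}(x) \leq C \Big( \frac{r(q)^2}{m^2}
+ \frac{d(q,\Lambda x)^2}{r(q)^2} \Big),
\qquad c \Lambda \leq r(q) \leq Cm.
\end{align*}
If $r(q)/\Lambda \to \infty$ along a subsequence, then $v_\infty$ is
bounded, contradicting $a_2 > 0$. Otherwise we may assume that lifts of
$q$, rescaled by $\Lambda^{-1}$, converge to a point $x_0 \neq 0$. In
this case $r(q)^2/m^2 \leq C \ell/m \to 0$, so
$v_\infty \leq C |x - x_0|^2$. Then $v_\infty(x_0) = 0$, which again
contradicts $a_2 > 0$.
\end{proof}

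\section{Asymptotics of the flow}
\label{asymptotics}

\subsection{The profile}
Let
\begin{align*}
v_\ell = \ell + \frac{\rho}{4\ell}.
\end{align*}
By definition, $v \geq \max \{ \ell, r^2/m \}$.
Proposition~\ref{product} and \eqref{pbound} therefore give
\begin{align}
\label{twosided}
v \asymp v_\ell \quad \text{on } X.
\end{align}

\begin{proposition}
\label{shape}
As $s \to \infty$, we have $\ell \to \infty$, and $v/v_\ell \to 1$
uniformly on $X$. Furthermore,
\begin{align}
\label{moments}
\Vol(\tilde{g}) \to V, \qquad \ell \F_1 \to V/2, \qquad
\F_\rho/\ell \to 2V.
\end{align}
\end{proposition}

\begin{proof}
By \eqref{twosided}, $\phi(o) \asymp 1/\ell \asymp \F_1$. So
\eqref{ineqs} and Lemma~\ref{core} give $\F_1' \leq -c \F_1^{n+1}$. Thus
$\F_1 \to 0$ and $\ell \to \infty$.

Differentiating \eqref{rep}, and using \eqref{green} and
\eqref{twosided}, we get $|\nabla u| \leq C \ell^{-n/2}$. So the
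functions $\ell^{(n-2)/2} u$ are uniformly Lipschitz on
$(X, \ell^{-2} g)$. Their maximum is $1$, attained at a bounded distance
from $o$. Along a subsequence of any sequence of times tending to
infinity, $\ell^{(n-2)/2} u(\ell x)$ converges locally uniformly on
$\RR^n \setminus \{0\}$ to a positive, $\Gamma$-invariant, Lipschitz
function $U$ with $\sup U = 1$. By \eqref{ueq} and \eqref{fzero},
\begin{align*}
- \Delta U = \tfrac{n(n-2)}{4} \, U^{\frac{n+2}{n-2}},
\end{align*}
and the singularity at the origin is removable. By \cite{CGS}, the
positive solutions on $\RR^n$ are the functions
$\big( a + |x-x_0|^2/(4a) \big)^{(2-n)/2}$. Invariance forces
$x_0 = 0$, and $\sup U = 1$ forces $a = 1$. In view of the Lipschitz
bound, $v/v_\ell \to 1$ uniformly on $\{ r \leq k \ell \}$, for each
fixed $k$.

Near $\infty$ we use the coordinates $y = \ell x/|x|^2$. On
$\{ |y| \leq 2 \}$ the metrics $\ell^2 \hat{g}$ converge to the
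Euclidean metric in $C^{3,\alpha}$. The conformal factor
$r^2 \phi/\ell$ of $\tilde{g}$ relative to them is bounded above and
below, by \eqref{twosided}. Since $R_{\tilde{g}}$ is bounded, elliptic
estimates show that this factor is uniformly Lipschitz on
$\{ |y| \leq 1 \}$. Hence the convergence is uniform up to $y = 0$.

Finally, $(1+|x|^2/4)^{-2} dx^2$ is the metric of the unit sphere, and
the functions $(1+|x|^2/4)^{-1}$ and $|x|^2 (1+|x|^2/4)^{-1}$ have
averages $1/2$ and $2$ on it. So \eqref{moments} follows from
\eqref{twosided} by dominated convergence.
\end{proof}

\subsection{The rate}

\begin{proposition}
\label{rate}
As $s \to \infty$, $\ell^n/s \to 2\kappa$.
\end{proposition}

\begin{proof}
We have $\ell \phi \leq 1$, and $\ell \phi \to 1$ pointwise on $X$.
Hence $H = (\beta + o(1)) \ell^{3-n}$. Define $\xi$ and $\eta$ by
\begin{align*}
Q = \frac{\beta}{4} \, \ell^{1-n} \, \xi, \qquad
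D = \frac{\beta}{16} \, \ell^{-1-n} \, \eta.
\end{align*}
The inequality $Q^2 \leq DH$ becomes
\begin{align}
\label{cs}
\xi^2 \leq (1+o(1)) \, \eta.
\end{align}

Let $\chi$ be a fixed cutoff function, equal to $1$ on $[0,1]$ and to
$0$ on $[2,\infty)$, and let $\chi_\ell = \chi(r/\ell)$. Note that
$(\nabla^2 v_\ell)^\circ = h/(4\ell)$. Since $h$ is trace-free and
divergence-free,
\begin{align*}
\int \chi_\ell \langle Z, h \rangle
= \frac{1}{4\ell} \int \chi_\ell |h|^2
+ \int (v - v_\ell) \langle \nabla^2 \chi_\ell, h \rangle
= \frac{\beta + o(1)}{4\ell}.
\end{align*}
Indeed, the last integrand is supported in
$\{ \ell \leq r \leq 2\ell \}$, where $v - v_\ell = o(\ell)$,
$|\nabla^2 \chi_\ell| \leq C \ell^{-2}$ and $|h| \leq C \ell^{-n}$. Next,
\begin{align*}
Q - \ell^{2-n} \int \chi_\ell \langle Z, h \rangle
= \int \phi^{n-3} \big( 1 - \chi_\ell (\ell \phi)^{2-n} \big)
\langle S, h \rangle.
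\end{align*}
The factor in parentheses is bounded, by \eqref{twosided}, and tends to
zero pointwise. As $h \in L^2$, the Cauchy-Schwarz inequality bounds the
right hand side by $o(1) \, \ell^{(3-n)/2} D^{1/2}$. We have shown that
\begin{align}
\label{xi}
|\xi - 1| \leq o(1) \, (1 + \sqrt{\eta}).
\end{align}
Together, \eqref{cs} and \eqref{xi} imply $\eta \geq 1 - o(1)$. Then
\eqref{xi} gives $|\xi - 1| \leq o(1) \eta$.

Note that $\gamma \beta/(8V) = 2\kappa/n$. So \eqref{ineqs} and
\eqref{moments} yield
\begin{align}
\label{logs}
\begin{split}
\ell^n (\log \F_1)' &\leq - \frac{2\kappa}{n} \big( 1 - o(1) \big) \eta, \\
\ell^n (\log \F_\rho)' &\leq \frac{2\kappa}{n} \big( 1 + o(1) \eta \big).
\end{split}
\end{align}
Consider the two differentiable functions
\begin{align*}
\Theta_- = \Big( \frac{V}{2\F_1} \Big)^{n}, \qquad
\Theta_+ = \Big( \frac{\F_\rho}{2V} \Big)^{n+1} \, \frac{2 \F_1}{V}.
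\end{align*}
By \eqref{moments}, both are asymptotic to $\ell^n$. From \eqref{logs}
and $\eta \geq 1 - o(1)$,
\begin{align*}
\ell^n (\log \Theta_-)' &\geq 2\kappa - o(1), \\
\ell^n (\log \Theta_+)' &\leq \frac{2\kappa}{n}
\Big( n + 1 - \big( 1 - o(1) \big) \eta \Big) \leq 2\kappa + o(1).
\end{align*}
Thus $\liminf \Theta_-' \geq 2\kappa \geq \limsup \Theta_+'$.
Integrating in $s$ proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{main} and Corollary \ref{normalized}}
Since $2s = |\log(T-t)|$ for $t$ near $T$, Proposition~\ref{rate} says
that $\ell/L \to 1$. So \eqref{profile} follows from
Proposition~\ref{shape}.

In the coordinates $x/\ell$, for each $\delta > 0$, the metric
$\tilde{g}$ converges uniformly on $\{ r \geq \delta \ell \}$ to the
round metric $(1+|x|^2/4)^{-2} dx^2$. The remaining region has
$\tilde{g}$-diameter at most $C\delta$. This proves the
Gromov-Hausdorff convergence to $S^n/\Gamma$.

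It remains to estimate derivatives. By \eqref{rescaled} and
\eqref{ueq},
\begin{align}
\label{fde}
\partial_s u^{\frac{n+2}{n-2}}
= \frac{2(n+2)}{n(n-2)} \Delta u + \frac{n+2}{2} \, u^{\frac{n+2}{n-2}}.
\end{align}
Since $|f| \leq 1$, the scale $\ell$ changes by a bounded factor on time
intervals of length one. Let $z$ be a point with $r(z) \leq \ell$, and
let $\sigma = \delta r(z)$ for a small fixed $\delta$. After rescaling
to unit radius, the ball $B(z,\sigma)$ has uniformly bounded geometry.
Rescale time by $\ell^2/\sigma^2 \geq 1$, and multiply $u$ by the value
of $\ell^{(n-2)/2}$ at the time in question. By \eqref{twosided},
\eqref{fde} becomes a uniformly parabolic equation in divergence form,
with a solution bounded above and below. The De Giorgi-Nash-Moser and
Schauder estimates give
\begin{align*}
|\nabla^j v| \leq C_j \, \ell \, r^{-j}
\quad \text{on } \{ r \leq \ell \}, \quad \text{for all } j \geq 0.
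\end{align*}
Consequently $v/\ell \to 1$ smoothly on compact sets, which means that
$L^2 \tilde{g} \to g$. The same estimates give
\begin{align*}
|\Rm_{\tilde{g}}|_{\tilde{g}}
\leq C \big( v^2 |\Rm_g| + v |\nabla^2 v| + |\nabla v|^2 \big)
\leq C \ell^2 r^{-2} \quad \text{on } \{ r \leq \ell \}.
\end{align*}
On $\{ r \geq \ell \}$, we apply the parabolic estimates in the chart
$\{ |y| \leq 2 \}$ from the proof of Proposition~\ref{shape}. They bound
the conformal factor in $C^{2,\alpha}$, so
$|\Rm_{\tilde{g}}|_{\tilde{g}} \leq C$ there. Therefore
$\ell^{-2} \sup |\Rm_{\tilde{g}}|_{\tilde{g}} \to \max |\Rm_g|$, which
is \eqref{curvrate}. This proves Theorem~\ref{main}.

For the corollary, \eqref{times} gives
$\tilde{g} = (1+o(1)) \frac{R_\infty}{n(n-1)} \bar{g}$. If $\bar{g}$ has
volume $V$, then $R_\infty = n(n-1)$ by \eqref{moments}. Hence
$\bar{g} = (1+o(1)) \tilde{g}$ and $|\log(T-t)| \sim n(n-1)\tau$, and
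the claim follows from \eqref{profile}. \qed

\begin{remark}
The Yamabe energy decreases along the flow, and by \eqref{fzero} and
\eqref{moments} its limit is $n(n-1) V^{2/n}$ for every initial metric.
So every flow line is minimizing. We recover the value
$|\Gamma|^{-2/n} \, Y(S^n)$ of the orbifold Yamabe constant, found for
hyperk\"ahler ALE four-manifolds in \cite{Viaclovsky}.
\end{remark}

\subsection{The Eguchi-Hanson space}
\label{eh}
Let $\sigma_1, \sigma_2, \sigma_3$ be a left-invariant orthonormal
coframe on the unit sphere $S^3$. The Eguchi-Hanson metric is
\begin{align*}
g = \Big( 1 - \frac{a^4}{r^4} \Big)^{-1} dr^2
+ r^2 (\sigma_1^2 + \sigma_2^2)
+ r^2 \Big( 1 - \frac{a^4}{r^4} \Big) \sigma_3^2, \qquad r \geq a,
\end{align*}
with $\Gamma = \{ \pm 1 \}$. Here $\rho = r^2$ up to an additive
constant, and $h$ has eigenvalues $\pm 2a^4/r^4$, each of multiplicity
two. Thus
\begin{align*}
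\beta = \pi^2 \int_a^\infty \frac{16 a^8}{r^8} \, r^3 dr = 4\pi^2 a^4,
\qquad V = \frac{4\pi^2}{3}, \qquad \kappa = \frac{5a^4}{8}.
\end{align*}
With the full tensor norm, $|\Rm_g|^2 = 384 \, a^8 r^{-12}$. By
\eqref{curvrate}, every solution on the compactified Eguchi-Hanson space
satisfies
\begin{align*}
\sup |\Rm_{g(t)}| = (1+o(1)) \,
\frac{\sqrt{\tfrac{5}{3} \, |\log(T-t)|}}{T-t}.
\end{align*}

\section{Questions}

\begin{itemize}
\item
What is the rate when $X$ is Ricci-flat and asymptotic to a cone which
is not flat? If the convergence to the cone is slow, then $h$ need not
be square integrable, and we expect a different power of the logarithm.
\vspace{2mm}
\item
Let $X$ be scalar-flat and ALE, with negative mass. Which initial
metrics on $\hat{X}$ concentrate at the orbifold point? There is no
Einstein metric to use in Theorem~\ref{mono} in this case.
\vspace{2mm}
\item
Does Theorem~\ref{einstein} extend to Einstein metrics with edge-cone
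singularities of angle less than $2\pi$? One would have to justify
\eqref{step2} along the edge.
\end{itemize}

\begin{thebibliography}{COV23}

\bibitem[BKN89]{BKN}
S.~Bando, A.~Kasue, and H.~Nakajima, \emph{On a construction of
coordinates at infinity on manifolds with fast curvature decay and
maximal volume growth}, Invent. Math. \textbf{97} (1989).

\bibitem[BH23]{BH}
O.~Biquard and H.-J. Hein, \emph{The renormalized volume of a
4-dimensional Ricci-flat ALE space}, J. Differential Geom. \textbf{123}
(2023).

\bibitem[Bre05]{Brendle1}
S.~Brendle, \emph{Convergence of the Yamabe flow for arbitrary initial
energy}, J. Differential Geom. \textbf{69} (2005).

\bibitem[Bre07]{Brendle2}
S.~Brendle, \emph{Convergence of the Yamabe flow in dimension 6 and
higher}, Invent. Math. \textbf{170} (2007).

\bibitem[CGS89]{CGS}
L.~Caffarelli, B.~Gidas, and J.~Spruck, \emph{Asymptotic symmetry and
local behavior of semilinear elliptic equations with critical Sobolev
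growth}, Comm. Pure Appl. Math. \textbf{42} (1989).

\bibitem[COV]{COV}
G.~Carron, J.~Olsen Lye, and B.~Vertman, \emph{Convergence of the Yamabe
flow on singular spaces with positive Yamabe constant},
arXiv:2106.01799.

\bibitem[CT94]{CT}
J.~Cheeger and G.~Tian, \emph{On the cone structure at infinity of Ricci
flat manifolds with Euclidean volume growth and quadratic curvature
decay}, Invent. Math. \textbf{118} (1994).

\bibitem[CY75]{CY}
S.~Y. Cheng and S.-T. Yau, \emph{Differential equations on Riemannian
manifolds and their geometric applications}, Comm. Pure Appl. Math.
\textbf{28} (1975).

\bibitem[CD]{CD}
B.~Choi and P.~Daskalopoulos, \emph{Yamabe flow: steady solitons and
type II singularities}, arXiv:1709.03192.

\bibitem[Cho92]{Chow}
B.~Chow, \emph{The Yamabe flow on locally conformally flat manifolds
with positive Ricci curvature}, Comm. Pure Appl. Math. \textbf{45}
(1992).

\bibitem[CM97]{CM}
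T.~H. Colding and W.~P. Minicozzi II, \emph{Harmonic functions with
polynomial growth}, J. Differential Geom. \textbf{46} (1997).

\bibitem[Dai06]{Dain}
S.~Dain, \emph{Generalized Korn's inequality and conformal Killing
vectors}, Calc. Var. Partial Differential Equations \textbf{25} (2006).

\bibitem[dPS01]{DS}
M.~del Pino and M.~S\'aez, \emph{On the extinction profile for solutions
of $u_t = \Delta u^{(N-2)/(N+2)}$}, Indiana Univ. Math. J. \textbf{50}
(2001).

\bibitem[GK02]{GK}
V.~A. Galaktionov and J.~R. King, \emph{Fast diffusion equation with
critical Sobolev exponent in a ball}, Nonlinearity \textbf{15} (2002).

\bibitem[Joy00]{Joyce}
D.~Joyce, \emph{Compact manifolds with special holonomy}, Oxford
University Press, 2000.

\bibitem[KS24]{KS}
K.~Kr\"oncke and \'A.~Szab\'o, \emph{Optimal coordinates for Ricci-flat
conifolds}, Calc. Var. Partial Differential Equations \textbf{63}
(2024).

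\bibitem[LY86]{LY}
P.~Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger
operator}, Acta Math. \textbf{156} (1986).

\bibitem[Oba71]{Obata}
M.~Obata, \emph{The conjectures on conformal transformations of
Riemannian manifolds}, J. Differential Geom. \textbf{6} (1971).

\bibitem[OV]{OV}
J.~Olsen Lye and B.~Vertman, \emph{Long-time existence of Yamabe flow on
singular spaces with positive Yamabe constant}, arXiv:2006.01544.

\bibitem[SS03]{SS}
H.~Schwetlick and M.~Struwe, \emph{Convergence of the Yamabe flow for
``large'' energies}, J. Reine Angew. Math. \textbf{562} (2003).

\bibitem[Tas65]{Tashiro}
Y.~Tashiro, \emph{Complete Riemannian manifolds and some vector fields},
Trans. Amer. Math. Soc. \textbf{117} (1965).

\bibitem[Via10]{Viaclovsky}
J.~A. Viaclovsky, \emph{Monopole metrics and the orbifold Yamabe
problem}, Ann. Inst. Fourier (Grenoble) \textbf{60} (2010).

\bibitem[Ye94]{Ye}
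R.~Ye, \emph{Global existence and convergence of Yamabe flow},
J. Differential Geom. \textbf{39} (1994).

\end{thebibliography}
\end{document}
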